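\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{\indent\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\indent\sc Lemma}
\newtheorem{proposition}[theorem]{\indent\sc Proposition}
\newtheorem{corollary}[theorem]{\indent\sc Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{\indent\sc Remark}

\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\Int}{\mathrm{Int}\,}
\newcommand{\ol}{\overline}
\newcommand{\lst}{\lambda_{\mathrm{st}}}
\newcommand{\cA}{\mathscr A}
\newcommand{\cB}{\mathscr B}
\newcommand{\cC}{\mathscr C}
\newcommand{\cE}{\mathscr E}
\newcommand{\cF}{\mathscr F}

\begin{document}

\title[Stabilized Liouville domains]{Stabilized Liouville domains are determined by their formal data}
\author{Claude}
\date{Autonomous unpublished manuscript}

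\begin{abstract}
We show that, in dimension at least six, the stabilization $V\times D^2$ of an arbitrary Liouville domain is determined up to Liouville homotopy by its almost symplectic structure. Nothing is assumed about the Morse type of $V$. This follows from an $h$-principle for a class of Liouville domains which contains all stabilizations and all flexible Weinstein domains.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Liouville domains}

A $1$-form $\lambda$ is a {\em Liouville form} if $d\lambda$ is symplectic. Its {\em Liouville field} $Z$ is given by $\iota(Z)d\lambda=\lambda$. On a compact manifold $X$ we call $\lambda$ {\em convex}, and $(X,\lambda)$ a {\em Liouville domain}, if $Z$ points strictly outward along $\p X$. Domains may be disconnected. Corners are allowed when $Z$ is outward along each face, and are rounded without comment. All manifolds are oriented, and all forms are compatible with the orientations.

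Write $\cC(X)$ for the space of convex Liouville forms and $\cA(X)$ for the space of non-degenerate $2$-forms. A {\em Liouville homotopy} is a path in $\cC(X)$. Two Liouville forms are {\em formally homotopic} if their differentials are connected in $\cA(X)$. A diffeomorphism $f\colon(X_0,\lambda_0)\to(X_1,\lambda_1)$ is a {\em deformation equivalence} if $f^*\lambda_1$ is Liouville homotopic to $\lambda_0$, and a {\em formal equivalence} if these forms are formally homotopic.

Deformation equivalent domains have symplectomorphic completions and, by Gray's theorem, contactomorphic boundaries. A symplectomorphism of the completions is a weaker relation: by Courte \cite{Co14}, it does not even force the boundaries to be diffeomorphic.

\subsection{Weinstein domains and stabilization}

A domain has {\em Morse type $\le k$} if it can be built from handles of index $\le k$. A Liouville domain is {\em Weinstein} if $Z$ is gradient-like for a Morse function constant on the boundary. In dimension $2n$ this forces Morse type $\le n$. Conversely, on a domain of dimension $2n\ge6$ and Morse type $\le n$, every formal class contains a {\em flexible} Weinstein structure, unique up to homotopy \cite{CE12}. Liouville domains of larger Morse type exist \cite{Mc91, MNW13}. Recently Xu \cite{Xu26} has constructed a finite type Liouville manifold which is diffeomorphic to a Weinstein manifold but symplectomorphic to none.

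Let $D_\eps\subset\mathbb C$ be the closed disc of radius $\eps$, with coordinate $z=x+iy$ and Liouville form $\lst=\frac12(x\,dy-y\,dx)$, and let $D=D_1$. The {\em stabilization} of a Liouville domain $(V,\mu)$ is $(V\times D,\mu+\lst)$. Eliashberg, Ogawa and Yoshiyasu \cite[Theorem 1.1]{EOY21} proved that if $V$ has dimension $2n-2\ge4$ and Morse type $\le n$, then the completion of $V\times D$ is symplectomorphic to a flexible Weinstein manifold. Under this hypothesis, therefore, the completion depends only on formal data.

\subsection{Main results}

We remove the hypothesis on the Morse type, and we replace symplectomorphism of completions by Liouville homotopy of domains.

\begin{theorem}\label{thm:main}
Let $V_0$ and $V_1$ be any Liouville domains of dimension $2n-2\ge4$. Then every formal equivalence $V_0\times D\to V_1\times D$ is a deformation equivalence. In particular, its restriction to the boundary is isotopic to a contactomorphism.
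\end{theorem}

\begin{remark}\label{rem:history}
\begin{enumerate}
\item The domains $V_0$ and $V_1$ need not be diffeomorphic, and their stabilizations need not admit Weinstein structures. For example, \cite{MNW13} provides Liouville domains $V=M^{2n-3}\times[0,1]$ with $M$ closed, and for $n\ge4$ the Morse type of $V\times D$ exceeds $n$.
\item The study of stabilizations up to symplectomorphism goes back to Eliashberg and Gromov \cite{EG91}. Their method, which is also that of \cite{EOY21}, is an infinite telescope of embeddings. It applies to manifolds of infinite type, which we do not consider, but it gives no control of the boundary. For domains, Breen and Christian \cite{BC21} proved that the torus bundle Liouville domains are stably Weinstein, and asked whether every Liouville domain is.
\end{enumerate}
\end{remark}

Theorem \ref{thm:main} is a case of an $h$-principle, for which we need some definitions. By a {\em sutured cobordism} we mean a compact manifold $P$ whose boundary consists of two faces $\p_-P$ and $\p_+P$, meeting in a corner along their common boundary. We require that neither $P$ nor $\p_-P$ has a closed component, and we allow $\p_-P=\emptyset$. A Liouville form $\mu$ on $P$ is {\em convex}, and $(P,\mu)$ is a {\em block}, if the Liouville field is strictly inward along $\p_-P$ and strictly outward along $\p_+P$. No condition is placed on the dynamics inside $P$.

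Let $(U,\lambda)$ be a Liouville domain of dimension $\dim P+2$, and let $\p_-P\times D_\eps\to\p U$ be an embedding which pulls $\lambda$ back to $\mu+\lst$. Then $U\cup(P\times D_\eps)$ is a Liouville domain, obtained by {\em attaching a stabilized block}. We call a Liouville domain {\em flexible} if it can be obtained from the empty domain by finitely many such attachments and deformation equivalences.

\begin{theorem}\label{thm:hp}
Let $X$ be a domain of dimension $2n\ge6$.
\begin{enumerate}
\item Formally homotopic flexible forms $\lambda_0,\lambda_1$ on $X$ are Liouville homotopic. Moreover, every path in $\cA(X)$ from $d\lambda_0$ to $d\lambda_1$ is homotopic, with fixed ends, to the differential of a Liouville homotopy.
\item A component of $\cA(X)$ contains the differential of a flexible form if and only if $X$ has Morse type $\le 2n-3$.
\end{enumerate}
\end{theorem}

A Liouville domain $V$ is a block with $\p_-V=\emptyset$. Hence $V\times D$ is flexible, and Theorem \ref{thm:main} follows from part (1). The next result justifies the terminology.

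\begin{theorem}\label{thm:Weinstein}
Flexible Weinstein domains of dimension $2n\ge6$ are flexible Liouville domains. Consequently, a flexible Liouville domain of dimension $2n\ge6$ and Morse type $\le n$ is Liouville homotopic to a flexible Weinstein domain.
\end{theorem}

Applied to stabilizations, this answers affirmatively the question on contact boundaries in \cite[Remark 1.2\,(2)]{EOY21}, as well as the question of Breen and Christian. It also lets us replace the disc in Theorem \ref{thm:main} by other factors. For products of a Weinstein and a flexible Weinstein factor, flexibility is due to Murphy and Siegel \cite[Proposition 3.4]{MS18}.

\begin{corollary}\label{cor:products}
Let $V$ be any Liouville domain and $F$ a flexible one, for instance a flexible Weinstein domain of dimension $\ge6$. Then $V\times F$ is flexible. Hence, in dimension $\ge6$, every formal equivalence between two such products is a deformation equivalence.
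\end{corollary}

\begin{proof}
Multiplication by $V$ preserves deformation equivalence. If $F=U\cup(P\times D_\eps)$, then $V\times F=(V\times U)\cup\big((V\times P)\times D_\eps\big)$. Shrink $V$ slightly in the second piece, using the Liouville flow, and round the corners. Then $V\times P$ is a block with negative face $V\times\p_-P$, and the claim follows by induction.
\end{proof}

We do not know whether flexibility of a domain is determined by its completion. In particular, we do not prove domain versions of the criteria in \cite[Theorems 1.3 and 1.4]{EOY21}.

\subsection*{Plan of the paper}

Section \ref{sec:recall} collects the known results which we use. Sections \ref{sec:pockets} and \ref{sec:convexification} contain the main construction, which makes a family of non-convex Liouville forms convex after one stabilization. We combine it with Cerf theory to prove Theorem \ref{thm:hp} in Section \ref{sec:proof-hp}, following the outline of the uniqueness proof for flexible Weinstein structures in \cite{CE12}. Theorem \ref{thm:Weinstein} is proved in Section \ref{sec:proof-W}.

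\section{Recollection of \texorpdfstring{$h$}{h}-principles}\label{sec:recall}

From now on $n\ge3$, and sutured cobordisms have dimension $2n-2$.

\subsection{Liouville forms on sutured cobordisms}

Every component of a sutured cobordism $P$ meets $\p_+P$. Hence $P$ can be built from a collar of $\p_-P$ by attaching {\em handles} $H=D^k\times D^{2n-2-k}$ with $k\le 2n-3$. Such a handle is itself a sutured cobordism, with $\p_-H=S^{k-1}\times D^{2n-2-k}$.

Call a Liouville form on $P$ {\em admissible} if its Liouville field is strictly inward along $\p_-P$, and strictly outward along $\p_+P$ at the points of the corner. This condition concerns only the germ along $\p_-P$.

\begin{lemma}\label{lem:Gromov}
\begin{enumerate}
\item The map $\mu\mapsto d\mu$ from the space of admissible forms to $\cA(P)$ is a weak homotopy equivalence.
\item Suppose that $\eta\in\cA(P)$ equals $d\mu$ near $\p_-P$, for an admissible germ $\mu$. Then the germ extends to an admissible form whose differential is homotopic to $\eta$ rel.~$\p_-P$.
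\end{enumerate}
\end{lemma}

\begin{proof}
The Liouville and contact conditions on $1$-forms are open and invariant under diffeomorphisms. By Gromov's theorem \cite{Gr86}, \cite[Chapters 7 and 10]{EM02}, they satisfy the parametric relative $h$-principle for extension over handles of non-maximal index. This gives (2), also with parameters.

An admissible germ is determined by the contact form it induces on $\p_-P$ and by the germ of its Liouville field, and the latter ranges over a convex set. Since $\p_-P$ has no closed components, Gromov's theorem for contact forms shows that $d$ is a weak homotopy equivalence on germs along $\p_-P$. Together with the parametric form of (2), this gives (1).
\end{proof}

\subsection{Contact embeddings of codimension two}

Isocontact embeddings of open contact manifolds satisfy the parametric $h$-principle already in codimension two. We use this in the following form. Here $S$ is a point or $[0,1]$, and $S_0\subset\p S$.

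\begin{theorem}[Gromov {\cite[3.4.3]{Gr86}}, see also {\cite[Section 12.3]{EM02}}]\label{thm:contact}
Let $Y$ be a closed $(2n-1)$-manifold and $N\times D\subset Y$ a codimension $0$ submanifold, where $N=N\times\{0\}$ is compact and has no closed components. For $s\in S$ let $\xi_s$ be contact structures on $Y$, let $\alpha_s$ be contact forms on $N$, and set $\zeta_s=\ker(\alpha_s+\lst)$. Let $\gamma_{s,u}$, $u\in[0,1]$, be a homotopy of almost contact structures on $TY|_N$ from $\xi_s$ to $\zeta_s$. For $s\in S_0$ assume that $\xi_s=\zeta_s$ near $N$ and that the homotopy is constant.

Then there are diffeomorphisms $\psi_{s,u}$ of $Y$, equal to the identity if $u=0$ or $s\in S_0$, such that $\psi_{s,1}^*\xi_s=\zeta_s$ near $N$, and such that along $N$ the family $\psi_{s,u}^*\xi_s$ is homotopic to $\gamma_{s,u}$ rel.~$(S\times\{0,1\})\cup(S_0\times[0,1])$.
\end{theorem}

To pass to this from the usual formulation, write $\gamma_{s,u}=F_{s,u}^*\xi_s$ for automorphisms $F_{s,u}$ of $TY|_N$ starting at the identity. They make the inclusion of $N$ a formal isocontact embedding with trivialized normal bundle. Deform it to a genuine one, carry the trivialization along, and apply the contact neighborhood theorem and isotopy extension. The dependence of the contact structures on $s$ is handled by Gray's theorem, applied for $\alpha_s$ on short parameter intervals after adding a collar to $N$.

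\subsection{Paths of Morse functions}

Functions on a domain $X$ are taken to have $\p X$ as their regular maximal level set.

\begin{theorem}[Hatcher--Wagoner \cite{HW73}, Igusa \cite{Ig88}]\label{thm:Cerf}
Let $\dim X=2n\ge6$. Any two Morse functions on $X$ with indices $\le2n-3$ are connected by a generic path of functions in which all non-degenerate critical points have index $\le 2n-3$.
\end{theorem}

This is a case of the two-index theorem, see also \cite[Chapter 9]{CE12}. That theorem removes the critical points of lowest index $i$ from a path of functions on a cobordism $W$, provided that they are absent at the ends, $(W,\p_-W)$ is $i$-connected, and $i<\dim W-3$. Here one changes the sign of the functions and takes $i=0,1,2$. The pair $(X,\p X)$ is $2$-connected by the assumption on the indices.

\subsection{Weinstein flexibility}

A Weinstein domain or cobordism of dimension $2n$ is {\em flexible} if its handles of index $n$ are attached along loose Legendrians in the sense of \cite{Mu12}. The following facts are used only in Section \ref{sec:proof-W}.

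\begin{theorem}\label{thm:flex}
\begin{enumerate}
\item {\rm(Murphy \cite{Mu12})} In a contact manifold of dimension $2n-1$, every formal Legendrian sphere is formally isotopic to a loose Legendrian sphere. Formally isotopic loose Legendrian spheres are Legendrian isotopic.
\item {\rm(\cite[Theorem 13.1]{CE12})} Let a $2n$-dimensional cobordism carry a Morse function with indices $\le n$, and a non-degenerate $2$-form which is a symplectization near the (possibly empty) negative boundary. Then the homotopy class of the form contains a flexible Weinstein structure with this function and this negative contact boundary.
\item {\rm(\cite[Corollary 14.2]{CE12})} A flexible Weinstein structure on a product cobordism of dimension $2n$ is Weinstein homotopic to one without critical points.
\end{enumerate}
\end{theorem}

\section{Pockets}\label{sec:pockets}

Let $\mu$ be a Liouville form and $\Sigma=\{g=0\}$ a hypersurface cooriented by $dg$. Its {\em characteristic field} $R$ is defined, up to a positive factor, by $\iota(R)d\mu=-dg$. Then $\mu(R)=dg(Z)$. We say that $\mu$ is {\em positive} at a point of $\Sigma$ if $\mu(R)>0$ there. Boundaries are cooriented outward, so positivity along a boundary means that $Z$ is outward. For a fixed symplectic form, positivity is a convex condition on the primitive, and it involves only the restriction of the primitive to $\Sigma$.

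Near an interior point of $\p_+P$ there is a {\em flow box}, that is, a chart $(q,r,t)\in\R^{2n-4}\times\R\times\R$ in which
\[
d\mu=\omega_q+dr\wedge dt,\qquad P=\{r\le0\},\qquad R=\p_t .
\]
Here $\omega_q$ is the standard symplectic form. A {\em pocket} is a smooth closed ball $M\subset P$ of full dimension, contained in a flow box, with two properties:
\begin{itemize}
\item $Q=M\cap\p P$ is a product $B\times I$ of a closed ball in the $q$-space and a closed $t$-interval;
\item near $M$, the form $d\mu$ has a primitive $\nu$ which is positive along $\p M$.
\end{itemize}
We call $Q$ the {\em window}, and write $\Int Q$ for its interior in $\p P$.

Let $\mu_s$, $s\in S$, be a family of admissible forms on $P$, where $S$ is a compact manifold, possibly with boundary. Its {\em bad set}
\[
\cB=\{(s,p)\in S\times\p_+P\mid \mu_s\text{ is not positive at }p\}
\]
is compact and misses $S\times\p_-P$. Fix a neighborhood $O$ of $\cB$ in $S\times(P\setminus\p_-P)$. The next lemma moves the bad set into windows of pockets. The use of finitely many disjoint transversals comes from Wilson's plug construction \cite{Wi66}; compare also \cite{HH19}.

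\begin{lemma}\label{lem:pockets}
There are finitely many open sets $S_i'\Subset S_i\subset S$, smooth families of pockets $M_{i,s}$, $s\in\ol S_i$, with windows $Q_{i,s}$, and a family of functions $f_s$ with the following properties. The pockets and the support of $f$ lie in $O$, the pockets are disjoint for each $s$, and $\mu_s+df_s$ is positive
\begin{enumerate}
\item[(a)] on $\p_+P$ outside the union of those $\Int Q_{i,s}$ for which $s\in S_i'$;
\item[(b)] on $\p M_{i,s}\setminus\Int Q_{i,s}$, for all $s\in\ol S_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
{\bf Step 1.} {\em Disjoint transversals.}
Flow boxes can be chosen to depend smoothly on $s$, locally in $S$. Choose finitely many such families inside $O$, indexed by $a$. The boundary part of the $a$-th one is $\Omega_a\times(-2\ell_a,2\ell_a)$, where $\Omega_a$ is an open set of pairs $(s,q)$. We arrange that $\cB$ is covered by sets $K_a\times[-\ell_a,\ell_a]$ with $K_a\subset\Omega_a$ compact.

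We choose finitely many pairwise disjoint sets
\[
T_i=\ol S_i\times B_i\times\{t_i\}\subset S\times\p_+P,\qquad |t_i|<\ell_{a(i)},
\]
each written in a chart $a(i)$, so that $K_a$ is covered by the sets $S_i'\times\Int B_i$ with $a(i)=a$. This is done one chart at a time. The $T_i$ already chosen are compact and transverse to the characteristics, so they meet a segment $\{(s,q)\}\times[-\ell_a,\ell_a]$ in a finite set. Each point of $K_a$ therefore has a neighborhood whose product with some open $t$-interval misses them. Take a finite subcover of $K_a$, and distinct levels $t_i$ in these intervals.

{\bf Step 2.} {\em Balls around the transversals.}
Choose concentric balls $B_i\Subset B_i'\Subset B_i''$. Choose a smooth convex disc $E_i$ in the half-plane $\{(r,t)\mid r\le0\}$ which meets the line $r=0$ in a segment $J_i$, with $t_i\in\Int J_i$. Round the corner of $B_i''\times E_i$, away from $B_i'\times E_i$, to get a smooth convex body $M_i^0$. If $B_i''$ is close to $B_i$ and $E_i$ is small, these bodies are disjoint for each $s$. The radial primitive $\nu$ centered at an interior point is positive along $\p M_i^0$.

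The part of $\p M_i^0$ over $B_i'$ is foliated by the closed characteristics $\{q\}\times\p E_i$. The integral of any primitive over one of them is the area $A_i>0$ of $E_i$.

{\bf Step 3.} {\em Property} (a).
Choose functions $\chi_i(s,q)\ge0$, supported in $S_i'\times\Int B_i$, with $\sum_{a(i)=a}\chi_i\ge1$ on $K_a$. For small $\sigma>0$ let $I_i=[t_i-\sigma,t_i+\sigma]\subset\Int J_i$ and $Q_i=B_i\times I_i$. Writing $\ell=\ell_{a(i)}$, choose $\phi_i(t)$ compactly supported in $(-2\ell,2\ell)$ so that
\begin{itemize}
\item $\phi_i'\le1$ everywhere, and $\phi_i'\ge0$ outside $\Int I_i$;
\item $\phi_i'=1$ on $[-\ell,\ell]\setminus\Int I_i$.
\end{itemize}
Thus $\phi_i$ decreases only inside $I_i$. Extend the functions $\chi_i\phi_i$ into $P$ with support in $O$, and set
\[
\mu'=\mu+C\sum_i d(\chi_i\phi_i).
\]
Outside the sets $S_i'\times\Int Q_i$, each term of the sum is non-negative on $R$. At the points of $\cB$ outside these sets, the sum has a positive lower bound independent of $\sigma$. So $\mu'$ satisfies (a) for a constant $C$ independent of $\sigma$.

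Since $\phi_j'\le1$ for all $j$, the function $\mu'(R)$ has an upper bound independent of $\sigma$. We can therefore fix $\sigma$ so small that
\begin{equation}\label{eq:short}
\int_{\{q\}\times I_i}\mu'_s<A_i\qquad\text{for all }(s,q)\in\ol S_i\times B_i'.
\end{equation}

{\bf Step 4.} {\em Property} (b).
Fix $i$ and drop it from the notation. By (a) and disjointness, $\mu'$ is positive on $(B'\times I)\setminus\Int Q$, and in particular at the ends of each arc $\{q\}\times I$. By \eqref{eq:short}, its integral over the complementary arc of $\{q\}\times\p E$ is positive. Hence there is a function $f_1$ on this circle, vanishing near $I$, such that $\mu'+df_1$ is positive outside $\Int I$. These conditions are convex, so a partition of unity makes $f_1$ smooth in $(s,q)$.

Write $\mu'=\nu+d\tau$ near $M^0$. Let $\beta(q)\in[0,1]$ be equal to $1$ near $B$ and supported in $\Int B'$, and put $f_2=\beta f_1-(1-\beta)\tau$ on $\p M^0$. As $\beta$ is constant along the characteristics,
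\[
(\mu'+df_2)(R)=\beta\,(\mu'+df_1)(R)+(1-\beta)\,\nu(R)>0
\]
on $\p M^0\setminus\Int Q$. Extend $f_2$ to a neighborhood of $\p M^0$ so that it vanishes near $Q$.

It remains to pull $M^0$ away from $\p P$ outside $Q$. Let $v(q,t)\ge0$ be a smooth convex function whose zero set is $Q$, and let $M$ be the image of $M^0$ under $(q,r,t)\mapsto(q,r-cv(q,t),t)$, where $c>0$. Then $M\cap\p P=Q$. For small $c$, the form $\nu$ is still positive on $\p M$, and $\mu'+df_2$ is still positive on $\p M\setminus\Int Q$.

Cut off $f_2$ outside a thin neighborhood of $\p M$. The result vanishes near $\p P$ and near the other pockets, so adding its differential preserves (a). Finally, shrink $S_i$ slightly and cut off in $s$.
\end{proof}

A {\em puncture} of $P$ is a parametrized half-ball in $P\setminus\p_-P$ whose flat face lies in $\p_+P$ and whose round face is properly embedded. Given finitely many disjoint punctures, let $P^\circ$ be the closure of their complement. It is a sutured cobordism, whose negative face is the disjoint union of $\p_-P$ and the round faces.

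\begin{corollary}\label{cor:punctures}
For every admissible form $\mu$ on $P$ there are punctures, and a function $f$ vanishing near $\p_-P$, such that $\mu+df$ is convex on $P^\circ$.
\end{corollary}

\begin{proof}
Apply Lemma \ref{lem:pockets} with $S$ a point. Write each pocket as $\{g\le0\}$, with $g=r+cv$ near its window. For small $\sigma>0$ the set $P\cap\{g\le\sigma\}$ is a half-ball, with flat face $\{cv\le\sigma\}\supset Q$. As $\sigma\to0$ its round face converges to $\p M\setminus\Int Q$, so by (b) the Liouville field crosses it into $P^\circ$. By (a) the field is outward along $\p_+P^\circ$.
\end{proof}

This is an elementary relative of the theorem of Eliashberg and Murphy \cite{EM23}, where the negative boundary is a closed overtwisted manifold.

\section{Convexity after one stabilization}\label{sec:convexification}

We now remove the bad set from the window of a stabilized pocket. The idea is to perturb the symplectic form so that the coordinate $x$ increases along a characteristic whenever it crosses the bad set. A steep function of $x$ then supplies the missing positivity.

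\begin{lemma}\label{lem:plug}
Let $M$ be a pocket with window $Q$, and suppose that $\mu$ is positive on $\Delta=\p M\setminus\Int Q$. There is a $1$-form $\theta$ on $P$, vanishing near $\ol{P\setminus M}$, with the following property. For every small $\delta>0$ there is a function $F$, defined near $M\times D$ and vanishing near $\Delta\times\{0\}$, such that
\[
\Lambda=\mu+\lst+\delta y\,\theta+dF
\]
is a Liouville form which is positive on $\p M\times D$ and on $M\times\p D$. The same holds for compact families.
\end{lemma}

\begin{proof}
Let $R$ be the characteristic field of $\p M$, and write $\mu=\nu+d\tau$ with $\nu(R)>0$. The set $K=\{p\in\p M\mid\mu(R)\le0\}$ is compact and misses $\ol{P\setminus M}$. Choose $\theta$, vanishing near $\ol{P\setminus M}$, so that $b=\theta(R)$ is non-negative on $\p M$ and positive on $K$. Choose $\zeta\colon P\to[0,1]$ equal to $0$ near $K$ and to $1$ near $\ol{P\setminus M}$. We also need three functions of a real variable $u$:
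\begin{itemize}
\item $\beta\colon\R\to[0,1]$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$;
\item $G$, with $G'\ge0$, $G(u)=u$ on $[-2,2]$, and $G'=0$ outside $[-3,3]$;
\item $\gamma$, supported in $[-1,1]$, with $\gamma'\le1$ and $\gamma(u)=u$ near $0$.
\end{itemize}
The function $\gamma$ can be taken arbitrarily $C^0$-small. Set
\[
\Phi(p,u)=\beta(u)\tau(p)+C\big(G(u)-\zeta(p)\gamma(u)\big).
\]
We claim that for suitable $C>0$ and $\gamma$ the function
\begin{align*}
E&=\nu(R)+R\Phi+b\,\p_u\Phi\\
&=\Big[(1-\beta)\nu(R)+\beta\mu(R)+b\,(CG'+\beta'\tau)\Big]-C\gamma\,R\zeta-Cb\,\zeta\gamma'
\end{align*}
has a positive lower bound on $\p M\times\R$.

For $|u|\ge2$ the bracket is at least $\nu(R)$. For $|u|\le2$ we have $G'=1$, and $(1-\beta)\nu(R)+\beta\mu(R)>0$ wherever $b=0$. By compactness the bracket is positive for large $C$. Fix such a $C$. The two remaining terms vanish unless $|u|\le1$ and $p\in\operatorname{supp}\zeta$. On this set
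\[
E=\mu(R)+Cb\,(1-\zeta\gamma')-C\gamma\,R\zeta\ \ge\ \mu(R)-C|\gamma|\,|R\zeta|.
\]
This is positive for small $\gamma$, because $\operatorname{supp}\zeta$ misses $K$. The claim follows.

Let $\kappa\colon D\to[0,1]$ be equal to $1$ near $0$ and to $0$ near $\p D$. Define
\[
F(p,z)=\kappa(z)\,\Phi(p,x/\delta)-\tau(p),
\]
so that $\Lambda=\nu+\lst+\delta y\theta+d\big(\kappa\,\Phi(p,x/\delta)\big)$. Near $\Delta\times\{0\}$ we have $\kappa=1$ and $\Phi=\tau$, so $F=0$. The form
\[
d\Lambda=(d\mu+\delta y\,d\theta)+(dx-\delta\theta)\wedge dy
\]
is symplectic for small $\delta$. Near $M\times\p D$ we have $\Lambda=\nu+\lst+\delta y\theta$, which is positive there for small $\delta$.

Let $R_y=R+O(\delta)$ span the kernel of $d\mu+\delta y\,d\theta$ on $\p M$. By the formula for $d\Lambda$, the characteristic field of $\p M\times D$ is
\[
R'=R_y+\delta\,\theta(R_y)\,\p_x .
\]
The function $\Phi$ and its first derivatives in $(p,u)$ are bounded, so
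\begin{align*}
\Lambda(R')&=\nu(R)+\kappa\,(R\Phi+b\,\p_u\Phi)+O(\delta)\\
&=(1-\kappa)\,\nu(R)+\kappa\,E(p,x/\delta)+O(\delta).
\end{align*}
This is positive for small $\delta$. In a compact family, $\theta$, $\zeta$ and $\tau$ can be chosen smoothly in the parameter, and $C$, $\gamma$, $\delta$ uniformly.
\end{proof}

\begin{theorem}\label{thm:convexification}
Let $\mu_s$, $s\in S$, be a compact family of admissible forms on $P$, and let $O$ be a neighborhood of its bad set. For every small $\eps>0$ there are Liouville forms $\Lambda_s$ on $P\times D_\eps$ which are positive on $\p_+P\times D_\eps$ and on $P\times\p D_\eps$. The family $\Lambda_s$ is homotopic to $\mu_s+\lst$ through families of Liouville forms, by a homotopy supported in $O\times D_\eps$.
\end{theorem}

\begin{proof}
Replace $\mu_s$ by the form $\mu_s+df_s$ of Lemma \ref{lem:pockets}. The pockets are disjoint, so we can treat each family $M=M_{i,s}$ separately. Choose functions $c_1,c_2,c_3\colon S\to[0,1]$ with compact support in $S_i$, such that $c_3=1$ near $\ol{S_i'}$, $c_2=1$ near $\operatorname{supp}c_3$, and $c_1=1$ near $\operatorname{supp}c_2$. With $\theta$, $\delta$ and $F$ from Lemma \ref{lem:plug}, put
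\[
\Lambda=\mu+\lst+c_2\,\delta y\,\theta+c_3\,dF
\]
near $M\times D$.

This form is positive on both faces of $M\times D$, for all $s\in\ol S_i$. Where $c_3=1$ this is Lemma \ref{lem:plug}. For $s\notin S_i'$, properties (a) and (b) show that $\mu$ is positive on all of $\p M$, so $\mu+\lst+c_2\delta y\theta$ is positive on both faces for small $\delta$. This settles the case $c_3=0$. If $0<c_3<1$, then $c_2=1$, and $\Lambda$ is a convex combination of two positive primitives of the same symplectic form.

Write $M=\{g\le0\}$ and $M^\sigma=P\cap\{g\le\sigma\}$, and let $Z$ be the Liouville field of $\Lambda$. By continuity, for small $\sigma>0$ the following hold on $M^\sigma\times D$:
\begin{enumerate}
\item[(i)] $dg(Z)>0$ where $0\le g\le\sigma$;
\item[(ii)] $Z$ is outward along $\p P\times D$;
\item[(iii)] $d|z|^2(Z)>0$ where $|z|^2\ge1-\sigma$;
\item[(iv)] $\theta=0$ and $F=0$ where $0<g\le\sigma$ and $|z|^2\le\sigma$.
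\end{enumerate}
For (ii) we use that $M$ meets $\p P$ only in $Q$, where $\p M$ and $\p P$ are tangent and equally cooriented. We also take $\sigma$ so small that the sets $M^\sigma$ are disjoint and lie in $O$.

Let $\eps^2<\sigma$. Choose a non-increasing function $\varphi$, equal to $1$ on $(-\infty,0]$ and to $\eps^2$ on $[\sigma/2,\infty)$, with $-\varphi'$ very large wherever $\sigma\le\varphi\le1-\sigma$. Set
\[
\rho=\eps^2+c_1\big(\varphi(g)-\eps^2\big)
\]
on each $M^\sigma$, and $\rho=\eps^2$ on the rest of $P$. By (iv), $\Lambda$ extends by $\mu+\lst$ to the whole disc bundle $\{(p,z)\mid |z|^2\le\rho(p)\}$. It is positive on the face over $\p_+P$, by (ii) and (a). On the other face we need
\[
d|z|^2(Z)-c_1\varphi'(g)\,dg(Z)>0 .
\]
By (i), the contribution of the second term is non-negative. The first term is positive outside the sets $M^\sigma$, and also when $c_1<1$, since in both cases $\Lambda=\mu+\lst$. When $c_1=1$, it is positive for $\varphi\ge1-\sigma$ by (iii), and for $\varphi\le\sigma$ by (iv). In the remaining range the second term dominates, by the choice of $\varphi$.

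Define $\Lambda_s$ as the pull-back of $\Lambda$ under $(p,z)\mapsto(p,\sqrt{\rho(p)}\,z/\eps)$. To obtain the homotopy, scale down to zero first $F$, then $\theta$, then $\rho-\eps^2$, and finally $f$.
\end{proof}

Here is a first application. The case $k=0$ is Theorem \ref{thm:main} for two formally homotopic forms on the same manifold $V$.

\begin{corollary}\label{cor:families}
If a map $S^k\to\cC(V)$ is null-homotopic in $\cA(V)$, then its stabilization is null-homotopic in $\cC(V\times D)$.
\end{corollary}

\begin{proof}
By Lemma \ref{lem:Gromov} the map extends to a family of Liouville forms parametrized by $D^{k+1}$. Its bad set lies over the interior of $D^{k+1}$. Apply Theorem \ref{thm:convexification}.
\end{proof}

\section{Proof of Theorem~\ref{thm:hp}}\label{sec:proof-hp}

\subsection{Gluing}

Consider a smooth decomposition $X=U\cup(P\times D)$, where the pieces are glued along $N\times D\subset\p U$ and $N=\p_-P$. We identify $X$ with $U\cup(P\times D_\eps)$ by the isotopy which shrinks the discs. A form on $X$ is {\em split} if it is convex on $U$ and equals $\mu+\lst$ on $P\times D_\eps$, for some $\eps$ and some convex $\mu$. Decreasing $\eps$ changes a split form by a Liouville homotopy, and we do this freely.

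\begin{lemma}\label{lem:gluing}
Let $S$ be a point or $[0,1]$, and $S_0\subset\p S$. For $s\in S$ let $\eta_s\in\cA(X)$ and $\lambda_s^U\in\cC(U)$, and let $\mu_s$ be admissible forms on $P$. Assume that:
\begin{itemize}
\item for $s\in S_0$, the forms $\lambda_s^U$ and $\mu_s$ define a split form $\lambda_s$ with $d\lambda_s=\eta_s$;
\item rel.~$S_0$, the family $\eta_s|_U$ is homotopic to $d\lambda^U_s$, and the family $\eta_s|_{P\times D}$ is homotopic to $d(\mu_s+\lst)$.
\end{itemize}
Then $\lambda_s$ extends to a family in $\cC(X)$, $s\in S$, with $d\lambda_s$ homotopic to $\eta_s$ rel.~$S_0$. If $\mu_{s_1}$ is convex at a given point $s_1$, then we can take $\lambda_{s_1}$ to be split, with block $\mu_{s_1}$ and with $\lambda_{s_1}|_U$ Liouville homotopic to $\lambda^U_{s_1}$.
\end{lemma}

\begin{proof}
Up to a contractible choice, a non-degenerate $2$-form on $TX|_N$ is an almost contact structure on $T(\p U)|_N$. Along $N$, the two given homotopies thus become homotopies $a$ and $b$ of almost contact structures. They have a common start, and they end at $\xi_s=\ker\lambda_s^U|_{\p U}$ and $\zeta_s=\ker(\mu_s|_N+\lst)$, respectively.

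Apply Theorem \ref{thm:contact} to the concatenation $\gamma=a^{-1}b$. Extend the resulting diffeotopies to $U$, and use them to pull back $\lambda_s^U$. Now $\xi_s=\zeta_s$ on $N\times D_\eps$ for small $\eps$, and $a$ has been replaced by a homotopy which is homotopic to $a\gamma$, hence to $b$.

Move $\p U$ along the Liouville flow in the completion of $U$, so that the contact forms agree on $N\times D_\eps$ as well. After the collars are matched by the Liouville flows, $\lambda_s^U$ and $\mu_s+\lst$ glue to Liouville forms on $U\cup(P\times D_\eps)$. Since $a$ and $b$ are now homotopic, the homotopy extension property lets us glue the two homotopies too. So the differentials of the glued forms are homotopic to $\eta_s$ rel.~$S_0$.

The glued forms fail to be convex only over the bad set of $\mu_s$. Correct them by Theorem \ref{thm:convexification}, with $O$ disjoint from $S\times N$ and from $(S_0\cup\{s_1\})\times P$.
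\end{proof}

For a subset $\cE\subset\pi_0\cC(U)$, let $\cE*P\subset\pi_0\cC(X)$ consist of the classes of split forms whose restrictions to $U$ represent elements of $\cE$.

Punctures $B_1,\dots,B_l$ of $P$ give a second decomposition
\[
X=U^\circ\cup(P^\circ\times D),\qquad U^\circ=U\sqcup\bigsqcup_j\,(B_j\times D).
\]
Let $\cE^\circ\subset\pi_0\cC(U^\circ)$ consist of the classes which lie in $\cE$ on $U$ and are standard on the balls $B_j\times D$. Define $\cE\star P\subset\pi_0\cC(X)$ as the union of the sets $\cE^\circ*P^\circ$ over all choices of punctures. The standard ball is a stabilization. Hence, if $\cE$ consists of flexible classes, so does $\cE\star P$.

\begin{lemma}\label{lem:monotone}
The set $\cE^\circ*P^\circ$ depends only on the number of punctures on each component of $\p_+P$, and it can only grow when punctures are added. More precisely, a split form with block $\mu$ is Liouville homotopic to a representative of $\cE^\circ*P^\circ$ whose block is formally homotopic to $\mu|_{P^\circ}$.
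\end{lemma}

\begin{proof}
Two systems of punctures with the same numbers are isotopic in $P$. Given a block $(P,\mu)$, take its boundary connected sum with a standard ball along $\p_+P$, using a Weinstein $1$-handle. This adds a cancelling pair of critical points, so it changes $\mu$ by a homotopy of convex forms fixed near $\p_-P$. The added ball is a puncture, whose round face is the foot of the $1$-handle. The form is convex on its complement, and its stabilization is a standard ball.
\end{proof}

\subsection{Handles}

We say that $\cE\subset\pi_0\cC(U)$ {\em satisfies the $h$-principle} if:
\begin{enumerate}
\item[(H1)] the map $\cE\to\pi_0\cA(U)$ is surjective;
\item[(H2)] whenever $\lambda_0$ and $\lambda_1$ represent elements of $\cE$, every path in $\cA(U)$ from $d\lambda_0$ to $d\lambda_1$ is homotopic, with fixed ends, to the differential of a Liouville homotopy.
\end{enumerate}
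In this case $\cE\to\pi_0\cA(U)$ is a bijection.

For a contractible manifold of dimension $2k$, the space $\cA$ is homotopy equivalent to $SO(2k)/U(k)$, which is connected and simply connected. Hence the standard class on a ball satisfies the $h$-principle, and $\cE^\circ$ satisfies it whenever $\cE$ does.

\begin{proposition}\label{prop:handle}
Let $X=U\cup(H\times D)$, where $H$ is a disjoint union of handles of index $\le2n-3$. If $\cE$ satisfies the $h$-principle, then so does $\cE\star H$.
\end{proposition}

\begin{proof}
For any choice of punctures, the components of $H^\circ$ are contractible. So $\cA(H^\circ)$ and $\cA(H^\circ\times D)$ are connected and simply connected.

Let $\eta\in\cA(X)$. By Lemma \ref{lem:Gromov} and Corollary \ref{cor:punctures}, some $H^\circ$ carries a convex form $\mu$. The form $d(\mu+\lst)$ is then homotopic to $\eta|_{H^\circ\times D}$. By (H1) for $\cE^\circ$, the class of $\eta|_{U^\circ}$ is realized by an element of $\cE^\circ$. Lemma \ref{lem:gluing}, with $S$ a point, now gives (H1) for $\cE\star H$.

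For (H2) we may change $\lambda_0$ and $\lambda_1$ by Liouville homotopies. By Lemma \ref{lem:monotone} we may thus assume that both are split for the same punctures, with blocks $\mu_0$ and $\mu_1$ on $H^\circ$. Let $\eta_s$ be the given path. Its restriction to $U^\circ$ is realized by a Liouville homotopy, by (H2) for $\cE^\circ$. Lemma \ref{lem:Gromov}\,(1) gives a path $\mu_s$ of admissible forms from $\mu_0$ to $\mu_1$. By simple connectivity, $d(\mu_s+\lst)$ is homotopic to $\eta_s|_{H^\circ\times D}$ with fixed ends. Apply Lemma \ref{lem:gluing} with $S_0=\{0,1\}$.
\end{proof}

Next we cut an arbitrary stabilized block into handles. Let $P=P_0\cup H_1\cup\dots\cup H_r$ be any smooth handle decomposition with indices $\le2n-3$, where $P_0$ is a collar of $\p_-P$. Absorbing $P_0\times D$ into $U$, we obtain $X$ from $U$ by attaching the handles $H_j\times D$ in order.

\begin{proposition}\label{prop:refine}
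For every $\cE\subset\pi_0\cC(U)$ we have $\cE*P\subset\cE\star H_1\star\dots\star H_r$.
\end{proposition}

\begin{proof}
Let $\lambda$ be a split form representing an element of $\cE*P$, with block $\mu$. Write $P_j=P_0\cup H_1\cup\dots\cup H_j$. We construct, by induction on $j$, punctures of the handles and a Liouville form $\mu'$ on $P_j$. This form will be formally homotopic to $\mu|_{P_j}$, and convex on each of $P_0,H_1^\circ,\dots,H_j^\circ$, hence on $P_j^\circ$.

For $j=0$, take a thin collar defined by the Liouville flow, and $\mu'=\mu$. Suppose that $\mu'$ has been constructed on $P_{j-1}$. The attaching sphere of $H_j$ has positive codimension in $\p_+P_{j-1}$, so after an isotopy the attaching region misses the punctures. Such an isotopy does not change the right-hand side of the asserted inclusion. The Liouville field is then outward along the attaching region, and its flow extends $\mu'$ to an admissible germ along $\p_-H_j$. By Lemma \ref{lem:Gromov}\,(2), $\mu'$ extends over $H_j$ so as to be formally homotopic to $\mu$ on $P_j$. Corollary \ref{cor:punctures}, applied to $H_j$, completes the step.

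We now have punctures of $P$. By Lemma \ref{lem:monotone} we may assume that $\lambda$ is split for the decomposition $U^\circ\cup(P^\circ\times D)$, with a block $\mu_0$ formally homotopic to $\mu_1=\mu'|_{P^\circ}$. Connect $\mu_0$ to $\mu_1$ through admissible forms, by Lemma \ref{lem:Gromov}\,(1). Apply Lemma \ref{lem:gluing} with $S=[0,1]$, $S_0=\{0\}$, $s_1=1$, and the constant families $d\lambda$ and $\lambda|_{U^\circ}$. The homotopies required there exist because $S$ contracts to $S_0$. We find that $\lambda$ is Liouville homotopic to a split form with block $\mu_1$, whose restriction to $U^\circ$ represents an element of $\cE^\circ$.

For this form, attaching $P_0\times D_\eps$ only moves $\p U$ along the Liouville flow. The rest of $X$ is obtained by adding, for $j=1,\dots,r$, the standard balls belonging to the punctures of $H_j$, and then the stabilized block $H_j^\circ\times D_{\eps_j}$. Here we shrink the radii to $\eps>\eps_1>\dots>\eps_r$, which keeps the Liouville field outward. Thus the class of $\lambda$ lies in $\cE\star H_1\star\dots\star H_r$.
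\end{proof}

\subsection{Independence of the Morse function}

Let $\phi$ be a Morse function on $X$ with indices $\le2n-3$. At each critical point, use two of the positive coordinates of a Morse chart as the factor $D$. Passing the $j$-th critical level then attaches $H_j\times D$, where $H_j$ is a disjoint union of handles. Starting from the one-element set $\cE_\emptyset=\pi_0\cC(\emptyset)$, define
\[
\cF(\phi)=\cE_\emptyset\star H_1\star\dots\star H_r\subset\pi_0\cC(X).
\]

This does not depend on the choices. Indeed, gradient-like fields form a convex set, and two Morse charts at a point of index $k$ differ, up to isotopy, by an element of $O(k)\times O(2n-k)$. As $2n-k\ge3$, each component of this group contains an element which fixes the factor $D$ and only reparametrizes the handle of dimension $2n-2$.

All classes in $\cF(\phi)$ are flexible, and $\cF(\phi)$ satisfies the $h$-principle by Proposition \ref{prop:handle}.

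\begin{proposition}\label{prop:Cerf}
The set $\cF(\phi)$ does not depend on $\phi$.
\end{proposition}

\begin{proof}
Each $\cF(\phi)$ maps bijectively to $\pi_0\cA(X)$, so an inclusion between two of these sets is an equality. Connect two functions by a path as in Theorem \ref{thm:Cerf}. Away from finitely many moments, the handle decomposition changes by an isotopy and $\cF$ is constant. There are two kinds of exceptional moments.

Suppose that two critical values cross. At that moment two disjoint handles $H$ and $H'$ are attached at once. By definition, $\cE\star(H\sqcup H')$ lies in both $\cE\star H\star H'$ and $\cE\star H'\star H$. So $\cF$ does not change.

Suppose that a pair of critical points of indices $k$ and $k+1\le2n-3$ is born. The local model is
\[
w^3-sw-|w'|^2+|w''|^2,\qquad w'\in\R^k,\quad w''\in\R^{2n-1-k}.
\]
Split off two of the coordinates $w''$, and let $U$ be the sublevel set just below the birth. Then the sublevel set just above it is $U\cup(P\times D)$, where $\p_-P$ is a disc. Before the birth, $P$ is presented as a collar of $\p_-P$. After it, $P$ is presented as a collar with two handles $H$ and $H'$.

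Any convex form on $U$ can be deformed so that the ball $\p_-P\times D_\eps\subset\p U$ is a standard contact chart. It then extends to a split form, with $P$ a piece of a symplectization. So $\cE\subset\cE*P$, and $\cE*P\subset\cE\star H\star H'$ by Proposition \ref{prop:refine}. Again $\cF$ does not change. A death is a birth in reverse.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hp}]
Let $(X,\lambda)$ be flexible. Decompose each of its blocks into handles of index $\le2n-3$. By induction on the number of blocks, Proposition \ref{prop:refine} shows that the class of $\lambda$ lies in $\cF(\phi)$ for some Morse function $\phi$ with indices $\le2n-3$. In particular, $X$ has Morse type $\le2n-3$.

Now let $X$ have Morse type $\le2n-3$, and let $\phi$ be any Morse function with indices $\le2n-3$. By the above and Proposition \ref{prop:Cerf}, $\cF(\phi)$ is exactly the set of flexible classes. Properties (H2) and (H1) of this set give statements (1) and (2).
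\end{proof}

\section{Proof of Theorem~\ref{thm:Weinstein}}\label{sec:proof-W}

By Gray's theorem, a Liouville homotopy of a domain carries along any handles or stabilized blocks attached to its boundary. We use this repeatedly.

Arguing by induction on the handles, let $(U,\lambda)$ be a flexible Liouville domain and let $W=U\cup w$, where $w$ is a Weinstein handle. If $w$ has index $<n$, then it is the stabilization of a Weinstein handle of dimension $2n-2$, which is a block. So $W$ is flexible.

Suppose that $w$ has index $n$ and is attached along a loose Legendrian sphere $L$. We shall create a cancelling pair in which the $n$-handle is made of stabilized blocks, and then let $w$ do the cancelling instead.

{\bf Step 1.} {\em A smooth cancelling pair.}
The cobordism $A=S^{n-1}\times[0,1]$ has the following handle decomposition. An $(n-1)$-handle attached along the equator splits $S^{n-1}$ into two spheres $c_1$ and $c_2$, and an $n$-handle then caps off $c_1$. Attach $A\times D^n$ to $U$ along a tubular neighborhood $L\times D^n$. The result is $U^+=U\cup e\cup h$, with handles $e$ and $h$ of indices $n-1$ and $n$. Collapsing $A$ identifies $U^+$ with $U$. By construction:
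\begin{itemize}
\item $c_1$ and $c_2$ are disjoint in $\p(U\cup e)$, and $h$ is attached along $c_1$;
\item $c_2$ meets the belt sphere of $e$ transversely in one point;
\item in $\p U^+=\p U$, the sphere $c_2$ is isotopic to $L$.
\end{itemize}

{\bf Step 2.} {\em A Liouville form on the pair.}
Give $U^+$ the formal class of $\lambda$. By Theorem \ref{thm:flex}\,(2), we can attach $e$ to $(U,\lambda)$ as a Weinstein handle in this class. The domain $U\cup e$ is flexible, because $e$ is subcritical.

As in the proof of (H1) in Proposition \ref{prop:handle}, Lemma \ref{lem:gluing} extends the structure over $h$ in the prescribed formal class, by adding standard balls and one stabilized block. This changes the form on $U\cup e$ by a Liouville homotopy. We undo that homotopy, at the cost of moving $c_1$ and $c_2$ by an ambient isotopy of $\p(U\cup e)$. The resulting form $\lambda^+$ on $U^+$ is flexible and formally homotopic to $\lambda$. By Theorem \ref{thm:hp} it is Liouville homotopic to $\lambda$.

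{\bf Step 3.} {\em Moving the Weinstein handle.}
The homotopy from $\lambda$ to $\lambda^+$ carries $L$ to a loose Legendrian sphere $L^+\subset\p U^+$, which is smoothly isotopic to $c_2$. A smooth isotopy transports the formal Legendrian structure of $L^+$ to $c_2$.

Apply Theorem \ref{thm:flex}\,(1) inside a tubular neighborhood of $c_2$ which misses $h$. We get a loose Legendrian sphere $L'$, formally isotopic to $c_2$ in this neighborhood. By the same theorem, $L'$ is Legendrian isotopic to $L^+$ in $\p U^+$. Let $w'$ be the Weinstein handle attached along $L'$. Then $W$ is deformation equivalent to
\[
U^+\cup w'=(U\cup e\cup w')\cup h .
\]

{\bf Step 4.} {\em Cancellation.}
In $\p(U\cup e)$, the sphere $L'$ is loose, and it is smoothly isotopic to a sphere which meets the belt sphere of $e$ transversely once. So $e$ and $w'$ form a flexible Weinstein cobordism which is diffeomorphic to a product. By Theorem \ref{thm:flex}\,(3), $U\cup e\cup w'$ is deformation equivalent to $U$, and is therefore flexible. Since $h$ consists of standard balls and a stabilized block, $W$ is flexible. This proves the first assertion.

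Finally, let $(X,\lambda)$ be a flexible Liouville domain of Morse type $\le n$. By Theorem \ref{thm:flex}\,(2), there is a flexible Weinstein form on $X$ which is formally homotopic to $\lambda$. It is a flexible Liouville form by the first assertion, so it is Liouville homotopic to $\lambda$ by Theorem \ref{thm:hp}.\hfill$\Box$

\end{document}
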